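# Global well-posedness of the mass-critical Schrödinger equation on every flat torus at arbitrarily low positive regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mass-critical nonlinear Schrödinger equation on an arbitrary flat torus, in any dimension, is globally well-posed in $H^s$ for every $0<s<1$. The data may be arbitrarily large in the defocusing case, and may have any mass below that of the ground state in the focusing case. The main new tool is a bilinear estimate of Euclidean strength on time intervals of length $N^{-\delta}$, for every $\delta>0$.

## 1. Introduction

Let $\Gamma\subset\mathbb R^d$ be any lattice and let $\mathbb T=\mathbb R^d/\Gamma$. We study
$$i\partial_tu+\Delta u=F(u):=\mu|u|^{4/d}u,\qquad u(0)=u_0,\qquad \mu=\pm1.\tag{1}$$
Throughout,
$$p=2+4/d,\qquad r=p/2=(d+2)/d,\qquad \alpha=\min(1,4/d).$$
Put $M_*=\infty$ if $\mu=1$. If $\mu=-1$, put $M_*=\|\Phi\|_{L^2(\mathbb R^d)}^2$, where $\Phi$ is the ground state of $\Delta\Phi-\Phi+\Phi^{p-1}=0$.

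**Theorem 1.** Let $d\ge1$ and $0<s<1$. For every $u_0\in H^s(\mathbb T)$ with $\|u_0\|_2^2<M_*$, equation (1) has a global solution $u\in C(\mathbb R;H^s)$. On each compact interval it is unique in the space $Y^s$ of Section 5 and depends continuously on $u_0$. Moreover,
$$\|u(t)\|_{H^s}\le C(u_0)(1+|t|)^{10/(s\alpha)}.$$

**Previous results.** Local well-posedness for $s>0$ on square tori with $d=1,2$ is due to Bourgain [B]. The best global results known to me are as follows.

* *The circle.* For large data the range was $s>4/9$ [DPST], then $s>2/5$ [LWX], and most recently $s>1/3$ (Dodson [D2]). Skouloudis and Yu [SY] reached $s>0$ for small mass and left large mass as an open problem.
* *Dimension two.* Herr and Kwak [HK1, HK2] reached $s>0$ for large data on the square torus. On irrational rectangular tori the range was $s>2/3$ [FSWW] and then $s>3/5$ (Schippa [S]). See [LSW] for a small-mass result in a special arithmetic setting.
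* *Dimensions $d\ge3$.* I know of no global result below $H^1$.

Theorem 1 settles the large-mass problem on the circle. It also gives the range $s>0$ on all two-dimensional tori and in all higher dimensions. It rests on two new linear theorems. We write $L^q(J)$ for $L^q(J\times\mathbb T)$ and $f_Q$ for the Fourier restriction of $f$ to $Q$.

**Theorem 2.** For each $\delta\in(0,1)$ there is $q\in(1,r)$ with the following property. Let $f_1,f_2$ have frequencies in cubes $Q_1,Q_2$ of side $N\ge1$ with $N\le\operatorname{dist}(Q_1,Q_2)\le2\sqrt d\,N$. If $|J|\le N^{-\delta}$, then
$$\|e^{it\Delta}f_1\,e^{it\Delta}f_2\|_{L^q(J)}\lesssim N^{d-(d+2)/q}\|f_1\|_2\|f_2\|_2.\tag{2}$$

**Theorem 3.** Let $\delta\in(0,1)$, let $f$ have frequencies in a cube of side $N\ge1$, and let $|J|\le N^{-\delta}$.

(a) $\|e^{it\Delta}f\|_{L^p(J)}\lesssim_\delta\|f\|_2$.

(b) Suppose $\|f\|_2\le1$ and $\|e^{it\Delta}f\|_{L^p(J)}\ge\omega>0$. Then there are a cube $Q$ of side $K\ge|J|^{-1/2}$ and a point $(t,x)\in J\times\mathbb T$ with $|e^{it\Delta}f_Q(x)|\ge c(\omega,\delta)K^{d/2}$.

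Lossless estimates as in (a) were known, even on logarithmic time scales, on the square two-torus [HK1] and on the circle [SY]. On general rectangular tori, Quinn [Q] proved (a) for one exponent $\delta$ depending on the dimension. To reach every $s>0$ we need every $\delta>0$.

**Method.** We use two tools also used by Bao and Wu [BW] for the periodic gKdV equation. They prove a periodic bilinear estimate that matches the Euclidean one up to a term counting returns around the circle. They then insert it into the $I$-method of [CKSTT].

Lemma 2.1 is the Schrödinger form of their estimate (compare [DPST]). It is the base case of an induction that carries the same principle below the critical exponent $r$. At each step we remove the resonant families of frequencies, namely those whose wave packets can meet twice. These families are sparser than the original one, and the remainder can concentrate only at few times. Dodson's Euclidean theorem then controls large solutions for time $N^{-\delta}$, and the $I$-method iterates that control.

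## 2. Notation and tools

Frequencies lie in $\Gamma^*=\{\xi:\xi\cdot\Gamma\subset2\pi\mathbb Z\}$, and $f=\sum\hat f(\xi)e^{ix\cdot\xi}$. Cubes are axis-parallel. The family of dyadic cubes of side $K$ is $\mathcal D_K$, and $\xi_\theta$ is the centre of $\theta$. The operators $P_{\le L},P_L,P_{>L}$ are smooth Littlewood–Paley projections. Constants may depend on $d,\Gamma,s,\delta$ and on a parameter $\varepsilon$ when one is present.

Fix a Schwartz function $\eta$ with $\eta\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\eta\subset[-\frac14,\frac14]$. Put $\eta_I(t)=\eta((t-\inf I)/|I|)$.

We use four major results.

**(A) Decoupling** [BD]. If $f$ has frequencies in $B(0,CN)$, $1\le L\le CN$ and $|I|=L^{-2}$, then
$$\|e^{it\Delta}f\|_{L^p(I)}\lesssim N^\varepsilon|I|^{1/p}\Big(\sum_Q\sup_t\|e^{it\Delta}f_Q\|^2_{L^p(\mathbb T)}\Big)^{1/2},$$
where $Q$ runs over a tiling by cubes of side $L$. This periodic form follows by applying $\ell^2$ decoupling to $\eta_I(t)\chi(x/R)e^{it\Delta}f$, with $\hat\chi\in C_c^\infty$, and letting $R\to\infty$. In particular, $\|e^{it\Delta}f\|_{L^p(I)}\lesssim N^\varepsilon\|f\|_2$ whenever $|I|\le1$.

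**(B) Refined decoupling** ([GIOW, Theorem 4.2], in the form of [DORZ, Theorem 1.1(a)]). Cover the $R^{-1}$-neighbourhood of a compact piece of the paraboloid in $\mathbb R^{1+d}$ by blocks of size $R^{-1/2}\times\dots\times R^{-1/2}\times R^{-1}$. Let $W_T$ be wave packets: each has Fourier support in a bounded dilate of a block and decays rapidly away from a dual tube $T$ of size $R^{1/2}\times\dots\times R^{1/2}\times R$. The tubes belonging to one block have bounded overlap.

Let $0<\varepsilon'\ll\varepsilon$. Suppose $\Omega\subset B(0,CR)$ is a union of $R^{1/2}$-cubes, each meeting at most $n$ of the dilated tubes $R^{\varepsilon'}T$. Then, up to errors decaying rapidly in $R$,
$$\Big\|\sum_TW_T\Big\|_{L^p(\Omega)}^p\lesssim R^\varepsilon n^{p/2-1}\sum_T\|W_T\|_p^p.$$

**(C) Bilinear restriction** ([T]; classical for $d=1$). The analogue of (2) on $\mathbb R\times\mathbb R^d$ holds for $q>\frac{d+3}{d+1}$. Fix $q_0\in(\frac{d+3}{d+1},r)$.

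**(D) Dodson's theorem** [D1]. For $M<M_*$ there is $S(M)<\infty$ such that every solution $U\in C(I;L^2(\mathbb R^d))\cap L^p(I\times\mathbb R^d)$ of (1) with mass at most $M$ satisfies $\|U\|_{L^p(I\times\mathbb R^d)}\le S(M)$.

In Sections 2 and 3 we write $u_i=e^{it\Delta}f_i$.

**Lemma 2.1.** Let $f_1$ have frequencies in a cube $Q$ of side $K\ge1$. Let the frequencies of $f_2$ be at distance at least $L\ge CK$ from $Q$, with $C$ large. Then
$$\|u_1u_2\|^2_{L^2(I)}\lesssim K^{d-1}(|I|+L^{-1})\|f_1\|_2^2\|f_2\|_2^2.$$

*Proof.* Apply Plancherel and Cauchy–Schwarz to $\eta_Iu_1u_2$. This gives the estimate with constant $|I|\sup_{\tau,\zeta}\#A_{\tau,\zeta}$, where
$$A_{\tau,\zeta}=\{\xi\in Q\cap\Gamma^*:\operatorname{dist}(\zeta-\xi,Q)\ge L,\ |\phi(\xi)-\tau|\le|I|^{-1}\},\qquad\phi(\xi)=|\xi|^2+|\zeta-\xi|^2.$$
If this set is nonempty, then $|\nabla\phi|\ge2L$ at some point of $Q$, and $\nabla\phi$ varies by $O(K)$ on $Q$. Hence some vector $e$ of a fixed basis of $\Gamma^*$ satisfies $|e\cdot\nabla\phi|\gtrsim L$ throughout $Q$. There are $O(K^{d-1})$ lattice lines in direction $e$ meeting $Q$. Each contains $O(1+(L|I|)^{-1})$ points of $A_{\tau,\zeta}$. ∎

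**Lemma 2.2.** If $Q$ has side $K\ge1$ and $0<|t|\le1$, then
$$\Big|\sum_{\xi\in Q\cap\Gamma^*}w(\xi)e^{i(x\cdot\xi-t|\xi|^2)}\Big|\lesssim K^d\big(|t|^{1/2}+(K^2|t|)^{-1/2}\big)\big(\|w\|_\infty+K\|\nabla w\|_\infty\big).$$

*Proof.* On each lattice line in a fixed basis direction, van der Corput's second derivative test bounds the unweighted partial sums by $C(K|t|^{1/2}+|t|^{-1/2})$. Sum by parts, and then sum over the $O(K^{d-1})$ lines. ∎

**Lemma 2.3.** Estimate (2) holds with $q=q_0$ when $|J|\le1/N$.

*Proof.* By Galilean invariance and time translation, assume $Q_i\subset B(0,CN)$ and $J\subset[0,1/N]$. Let $\Pi_i$ be a smooth multiplier equal to $1$ on $Q_i$ and supported within $N/4$ of $Q_i$. For $t\in J$ and $|x|\ge C'$, the Euclidean kernel of $e^{it\Delta}\Pi_i$ is $O_A(N^d(N|x|)^{-A})$. So on a fundamental domain,
$$u_i=e^{it\Delta}\Pi_i(1_Bf_i)+O_A(N^{-A}\|f_i\|_2),$$
where $B\subset\mathbb R^d$ is a fixed large ball. Now apply (C). ∎

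## 3. Proof of Theorem 2

We may assume that $N$ is large, $\|f_i\|_2\le1$ and $Q_i\subset B(0,CN)$. In Lemmas 3.1–3.3, $K$ is a power of two, $I=[t_0,t_0+K^{-2}]$, and
$$N^{\delta/4}\le K\le N^{1/2},\qquad0<\varepsilon<\delta/100,\qquad\rho=N^\varepsilon/K,\qquad N^{-1}\le\beta\le1.$$
The functions $f,h$ below have $L^2$ norm at most $1$ and frequencies in $Q_1$.

**Lemma 3.1.** Given $h$, there is a finitely supported positive measure $m$ on pairs $(\theta,y)\in\mathcal D_K\times\mathbb T$ with the following properties. First, $\sum_ym(\theta,y)\le C_0\|h_\theta\|_2^2$. Second, if
$$A(t,x)=\{(\theta,y):\operatorname{dist}(x-y-2(t-t_0)\xi_\theta,\Gamma)\le\rho\},$$
and $\mathcal L=\{(t,x)\in I\times\mathbb T:m(A(t,x))\le\beta\}$, then
$$\|e^{it\Delta}h\|_{L^p(\mathcal L)}\lesssim N^\varepsilon\beta^{1/(d+2)}.$$

*Proof.* Take $t_0=0$ and lift everything to $\mathbb R^d$. Choose a Schwartz function $\psi$ with small Fourier support and $\sum_{y\in\Gamma}\psi(\cdot-y)=1$. For $y\in K^{-1}\Gamma$ put
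$$h_{\theta,y}=\psi(K(\cdot-y))h_\theta,\qquad m(\theta,y)=\|h_{\theta,y}\|^2_{L^2(\mathbb R^d)},\qquad W_{\theta,y}=\eta_Ie^{it\Delta}h_{\theta,y}.$$
The weights are $\Gamma$-periodic in $y$, and their sum over $y$ modulo $\Gamma$ is at most $C_0\|h_\theta\|_2^2$. We have $\sum W_{\theta,y}=\eta_Ie^{it\Delta}h$ and
$$|W_{\theta,y}|\lesssim_AK^{d/2}\big(1+K|x-y-2t\xi_\theta|+K^2|t|\big)^{-A}.$$
The Euclidean Strichartz inequality gives $\|W_{\theta,y}\|_p^2\lesssim m(\theta,y)$. In the variables $(N^2t,Nx)$, these functions are wave packets as in (B), with $R=N^2/K^2\in[N,N^2]$.

We work on $I\times B(0,CN/K^2)$. This ball contains $\gtrsim V:=(N/K^2)^d$ fundamental domains. With negligible error, discard the packets with $|y|\gg N/K^2$ and those whose $L^p$ norm is below a large negative power of $N$. Split the rest into $O(\log N)$ classes with $\|W_{\theta,y}\|_p\sim\lambda$. In each class, $\sum\lambda^2\lesssim V$.

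Consider a rescaled $R^{1/2}$-cube containing a point $(t,x)$ of the lift of $\mathcal L$. If $\varepsilon'$ is small, every dilated tube meeting this cube has $|x-y-2t\xi_\theta|\le\rho$. Since $\rho\ll1$, distinct such tubes give distinct elements of $A(t,x)$. So each class contains $O(\beta/\lambda^2)$ of them.

By (B), applied with a small multiple of $\varepsilon$, the $p$-th power of the norm contributed by one class is
$$\lesssim N^\varepsilon(\beta/\lambda^2)^{2/d}\sum\lambda^p\lesssim N^\varepsilon\beta^{2/d}V.$$
Divide by $V$, take $p$-th roots, and sum over the classes. ∎

Call a family $\mathcal F\subset\mathcal D_K$ **$\tau$-resonant** if there is $z$ such that $\operatorname{dist}(2\tau\xi_\theta-z,\Gamma)\le2\rho$ for all $\theta\in\mathcal F$. Since $\rho\ll1$, any two members satisfy
$$|\xi_\theta-\xi_{\theta'}|\le2\rho/\tau\qquad\text{or}\qquad|\xi_\theta-\xi_{\theta'}|\ge c/\tau.\tag{3}$$
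The next lemma is a variant of Bourgain's bush argument.

**Lemma 3.2 (resonant decomposition).** Let $0<\tau_1<\tau_2$. One can write $f=\sum_jf^j+h$, where the pieces are restrictions of $f$ to disjoint families in $\mathcal D_K$, and find a closed set $H\subset I$, so that the following hold.

1. There are $O(\beta^{-2})$ pieces $f^j$. The family of each is $\tau$-resonant for some $\tau\in[\tau_1,\tau_2]$.
2. The part of $H$ in any interval of length $\tau_2$ is covered by $O(\beta^{-1})$ intervals of length $\tau_1$.
3. $\|e^{it\Delta}h\|_{L^p(I\setminus H)}\lesssim N^\varepsilon\beta^{1/(d+2)}$.

*Proof.* Repeatedly remove any $\tau$-resonant family, with $\tau\in[\tau_1,\tau_2]$, on which the remaining function has squared $L^2$ norm greater than $\beta^2/(2C_0^2)$. This stops after $O(\beta^{-2})$ steps. Apply Lemma 3.1 to the remainder $h$. Let $H$ be the set of $t\in I$ such that $m(A(t,x))>\beta$ for some $x$. Properties 1 and 3 follow.

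For property 2, take $n$ points $(t_i,x_i)$ whose sets $A_i=A(t_i,x_i)$ satisfy $m(A_i)>\beta$, with $\tau_1\le|t_i-t_j|\le\tau_2$ for $i\ne j$. The cubes occurring in $A_i\cap A_j$ form a $|t_i-t_j|$-resonant family. Hence $m(A_i\cap A_j)\le\beta^2/(2C_0)$.

Put $\sigma=\sum m(A_i)\ge n\beta$. The total mass of $m$ is at most $C_0$, so Cauchy–Schwarz gives
$$\sigma^2\le C_0\sum_{i,j}m(A_i\cap A_j)\le C_0\sigma+\tfrac12n^2\beta^2\le C_0\sigma+\tfrac12\sigma^2.$$
Thus $n\le2C_0/\beta$. Taking a maximal $\tau_1$-separated set of times proves property 2. ∎

Call $f$ **$L$-sparse** if its frequencies are covered by cubes of $\mathcal D_K$ whose centres are pairwise at least $L$ apart.

**Lemma 3.3.** There is $c_1=c_1(d,\delta)>0$ such that every $K^2$-sparse $f$ satisfies
$$\|e^{it\Delta}f\cdot u_2\|_{L^r(I)}\lesssim N^{-c_1}.$$

*Proof.* First suppose that $f$ lives in one cube of $\mathcal D_K$, and put $w=e^{it\Delta}f\cdot u_2$. Since $K^2\le N$, Lemma 2.1 gives
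$$\|w\|_{L^2(I)}\lesssim K^{-1/2}K^{d-(d+2)/2}.$$
If $d\ge2$, interpolate with $\|w\|_{L^1(I)}\le K^{-2}$. If $d=1$, interpolate with $\|w\|_{L^6(I)}\lesssim K^{1/2}N^\varepsilon$, which follows from Bernstein's inequality and (A). Since $d-(d+2)/r=0$, we obtain $\|w\|_{L^r(I)}\lesssim N^{-c}$ for some $c>0$.

Now put $L_k=K^{2+k/5}$, and let $b_k$ be the supremum of $\|e^{it\Delta}f\cdot u_2\|_{L^r(I)}$ over $L_k$-sparse $f$. If $L_k>CN$, only one cube occurs, so $b_k\lesssim N^{-c}$. This is the case for $k=\lceil20/\delta\rceil$.

Suppose instead that $L=L_k\le CN$. Apply Lemma 3.2 with
$$\tau_1=L^{-1}K^{-1/2},\qquad\tau_2=L^{-1}K^{-1/4}.$$
Then $2\rho/\tau_1<L$ and $c/\tau_2\ge L_{k+1}$. By (3), each $f^j$ is $L_{k+1}$-sparse.

We have $L^{-2}\le\tau_1\le\tau_2\le|I|$. So $H$ is covered by intervals of length $L^{-2}$ with total length $O(\beta^{-1}K^{-1/4}K^{-2})$. Each cube $Q$ of side $L$ meets $O(1)$ of the $K$-cubes of $h$, so Bernstein's inequality gives $\|e^{it\Delta}h_Q\|_{L^p(\mathbb T)}\lesssim K^{2/p}\|h_Q\|_2$. Applying (A) on each interval of the cover yields
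$$\|e^{it\Delta}h\|_{L^p(H)}\lesssim N^\varepsilon(\beta^{-1}K^{-1/4})^{1/p}.$$
Since $\|u_2\|_{L^p(I)}\lesssim N^\varepsilon$, we conclude that
$$b_k\lesssim\beta^{-2}b_{k+1}+N^{2\varepsilon}\Big(\beta^{1/(d+2)}+(\beta^{-1}N^{-\delta/16})^{1/p}\Big).$$
If $b_{k+1}\lesssim N^{-c}$, choose $\beta=N^{-\min(c/4,\delta/32)}$ and then choose $\varepsilon$ small. This gives $b_k\lesssim N^{-c'}$ with $c'=c'(c,d,\delta)>0$. After at most $\lceil20/\delta\rceil$ steps we reach $k=0$. ∎

**Lemma 3.4 (small values).** Let $E_0=\{|u_1u_2|\le N^{d-\delta/8}\}$. There is $c_2=c_2(d,\delta)>0$ such that $\|1_{E_0}u_1u_2\|_{L^r(J)}\lesssim N^{-c_2}$.

*Proof.* Put $X(K)=\sup_{|I|=K^{-2}}\|1_{E_0}u_1u_2\|_{L^r(I)}$. For $K\ge N^{1/2}$, Lemma 2.3 gives
$$X(K)^r\lesssim N^{(d-\delta/8)(r-q_0)}N^{dq_0-d-2}=N^{-\delta(r-q_0)/8}.$$

For $N^{\delta/4}\le K\le N^{1/2}$, choose a dyadic $D\sim N^{c_1/(4d)}$. Apply Lemma 3.2 to $f_1$ with $\tau_1=(DK)^{-2}$ and $\tau_2=K^{-2}$. By (3), a ball of radius $K^2$ contains $O((N^\varepsilon D^2)^d)$ centres from the family of $f^j$. Greedy colouring therefore splits $f^j$ into $O((N^\varepsilon D^2)^d)$ pieces that are $K^2$-sparse.

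On $I\setminus H$, use Lemma 3.3 for these pieces and property 3 for $h$. On $H$, use property 2 and the definition of $X(DK)$. This gives
$$X(K)\lesssim\beta^{-1}X(DK)+\beta^{-2}N^{d\varepsilon-c_1/2}+N^{2\varepsilon}\beta^{1/(d+2)}.$$
If $X(DK)\lesssim N^{-c}$ with $c\le1$, take $\beta=N^{-\min(c/2,c_1/8)}$ and then $\varepsilon$ small. We obtain $X(K)\lesssim N^{-c'}$ with $c'>0$.

After $O(d/c_1)$ steps this bounds $X(K)$ for the largest dyadic $K\le N^{\delta/2}$. For that $K$ we have $|J|\le K^{-2}$. ∎

The next proof begins with Bourgain's level-set argument [B].

**Lemma 3.5 (large values).** For $\lambda\ge N^{d-\delta/8}$, the set $E_\lambda=\{(t,x)\in J\times\mathbb T:|u_1u_2|>\lambda\}$ satisfies
$$\lambda^{q_0}|E_\lambda|\lesssim N^{dq_0-d-2}.$$

*Proof.* Cover $J$ by consecutive intervals $I_k$ of length $1/N$. Keeping only the even or only the odd $k$, we obtain a set $E=\bigcup E^k\subset E_\lambda$ with $E^k\subset I_k\times\mathbb T$ and $|E|\ge|E_\lambda|/2$.

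Define $T_{i,k}:L^2(\mathbb T)\to L^2(E^k)$ by $T_{i,k}g=e^{it\Delta}g_{Q_i}$. By Lemma 2.2, the kernel of $T_{i,k}T_{i,l}^*$ is $O(N^{d-\delta/2})$ when $k\ne l$. Hence, for $\varphi=(\varphi_k)\in L^2(E)$,
$$|\langle u_i,\varphi\rangle|^2\le\Big\|\sum_kT^*_{i,k}\varphi_k\Big\|_2^2\le\sum_k\|T^*_{i,k}\varphi_k\|_2^2+\sigma\|\varphi\|_2^2,\qquad\sigma=CN^{d-\delta/2}|E|.$$
The Hahn–Banach and Riesz theorems now give $g_{i,k}$ and $e_i$ such that
$$u_i=T_{i,k}g_{i,k}+e_i\ \text{ on }E^k,\qquad\sum_k\|g_{i,k}\|_2^2\le1,\qquad\|e_i\|^2_{L^2(E)}\le\sigma.$$

On at least half of $E$ we have $|e_1|+|e_2|\lesssim N^{d/2-\delta/4}$. Since $|u_i|\lesssim N^{d/2}$, at these points $|T_{1,k}g_{1,k}\,T_{2,k}g_{2,k}|\ge\lambda/2$. Lemma 2.3 gives
$$\lambda^{q_0}|E|\lesssim N^{dq_0-d-2}\sum_k\big(\|g_{1,k}\|_2\|g_{2,k}\|_2\big)^{q_0}\le N^{dq_0-d-2}.\qquad∎$$

To prove Theorem 2, choose $q\in(q_0,r)$ with $d-(d+2)/q\ge-c_2$. Lemma 3.4 and Hölder's inequality bound the contribution of $E_0$. By Lemma 3.5, the integral of $|u_1u_2|^q$ over the complement is
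$$\lesssim\sum_{\lambda\lesssim N^d\text{ dyadic}}\lambda^{q-q_0}N^{dq_0-d-2}\lesssim N^{dq-d-2}.\qquad∎$$

## 4. Proof of Theorem 3

We adapt the Whitney argument of [TVV, BV]. Let $\|f\|_2\le1$ and $u=e^{it\Delta}f$. Choose a dyadic $K_0$ with $|J|^{-1/2}\le K_0<2|J|^{-1/2}$.

Call two cubes adjacent if their closures meet. For $Q,Q'\in\mathcal D_K$ with $K\ge K_0$, write $Q\approx Q'$ if they are non-adjacent with adjacent parents, or if $K=K_0$ and they are adjacent. Then $u^2=\sum_{Q\approx Q'}u_Qu_{Q'}$. Each term satisfies
$$\|\eta_Ju_Qu_{Q'}\|_{L^q(\mathbb R)}\lesssim K^{d-(d+2)/q}\|f_Q\|_2\|f_{Q'}\|_2.$$
For adjacent cubes this follows from Hölder and Bernstein. For a nonzero non-adjacent term we have $K\lesssim N$, so we may apply Theorem 2 and sum over translates of $J$.

Interpolate this bilinear bound with the trivial bound $\ell^1\times\ell^1\to L^\infty$. For some $q_1\in(q,r)$ and $\sigma\in(1,2)$ we obtain
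$$\|\eta_Ju_Qu_{Q'}\|_{q_1}\lesssim K^{d-(d+2)/q_1}A_QA_{Q'},\qquad A_Q:=|Q|^{1/2-1/\sigma}\|\hat f\|_{\ell^\sigma(Q)}.\tag{4}$$
Also $\|u_Q\|_\infty\lesssim K^{d/2}A_Q$. Hence $\|\eta_Ju_Qu_{Q'}\|_r\lesssim A_QA_{Q'}$.

We claim that
$$\sum_QA_Q^b\lesssim_b1\qquad(b>2),\tag{5}$$
where the sum is over all dyadic cubes of side at least $1$. On each $Q$, split $\hat f$ at height $|Q|^{-1/2}$. For the large parts, the sum of the $\sigma$-th powers of the corresponding quantities is
$$\sum_\xi|\hat f(\xi)|^\sigma\sum_{K^d>|\hat f(\xi)|^{-2}}K^{d(\sigma/2-1)}\lesssim1,$$
and $\ell^\sigma\subset\ell^b$. For the small parts, Hölder's inequality bounds the sum of the $b$-th powers by a constant times
$$\sum_\xi|\hat f(\xi)|^b\sum_{K^d\le|\hat f(\xi)|^{-2}}K^{d(b/2-1)}\lesssim1.$$
This proves (5).

On the space-time Fourier support of $\eta_Ju_Qu_{Q'}$ we have $\zeta\in Q+Q'$. For non-adjacent cubes we also have $-\tau-|\zeta|^2/2\in[K^2/4,CK^2]$. For adjacent cubes we have $|\tau+|\zeta|^2/2|\lesssim K_0^2$.

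Slight enlargements of these regions have bounded overlap. They carry smooth cutoffs that are affine images of fixed bump functions, and so have uniformly integrable kernels. Interpolation between $L^1$, $L^2$ and $L^\infty$ therefore shows that, for any set $\mathcal W$ of pairs,
$$\Big\|\sum_{\mathcal W}\eta_Ju_Qu_{Q'}\Big\|_r\lesssim\Big(\sum_{\mathcal W}(A_QA_{Q'})^{r_*}\Big)^{1/r_*},\qquad r_*=\min(r,r')>1.$$
Each cube has $O(1)$ partners, so (5) proves (a).

For (b), fix $2<b<2r_*$. The pairs with $A_Q,A_{Q'}\le\kappa$ contribute $O(\kappa^{2-b/r_*})$, which is at most $\omega^2/2$ for a suitable $\kappa=\kappa(\omega)$. There are $O(\kappa^{-b})$ other pairs, so one of them has $\|u_Qu_{Q'}\|_{L^r(J)}\gtrsim_\omega1$. By (4) and Hölder's inequality, $\|u_Qu_{Q'}\|_{L^\infty(J)}\gtrsim_\omega K^d$. Since $|u_{Q'}|\lesssim K^{d/2}$, part (b) follows. ∎

## 5. Local theory

From now on, fix $0<s<1$ and
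$$\delta=s\alpha/10.$$
We use the spaces of [HTT]:
$$\|u\|^2_{Y^s(J)}=\sum_\xi\langle\xi\rangle^{2s}\|e^{it|\xi|^2}\hat u(t,\xi)\|^2_{V^2(J)},\qquad Y=Y^0.$$
The $V^2$ norm of a right-continuous function is its supremum plus its $2$-variation. Let $\mathcal KG=\int_{\inf J}^te^{i(t-t')\Delta}G(t')\,dt'$. The following facts are standard [HHK, HTT].

* The supremum and the $2$-variation of $e^{-it\Delta}u(t)$ in $L^2$ are $O(\|u\|_Y)$. Because $V^2\subset U^p$, $L^p$ estimates for free solutions transfer to $Y$.
* For $G\in L^1(J)$ we have $\|\mathcal KG\|_Y\lesssim\sup|\iint G\bar z|$. The supremum is over $z$ with finitely many spatial modes and $\|z\|_Y\le1$.

Let $N\ge1$ be dyadic and $|J|\le N^{-\delta}$. Space-time norms below are taken over $J$. Write $u^h=u(\cdot-h)$, and let $\Lambda=\Lambda_N$ be the multiplier with symbol $\min(|\xi|/N,(|\xi|/N)^s)$. Comparing symbols gives
$$\|\Lambda u\|_Y^2\sim N^{-2s}\int_{|h|\le1/N}\|u^h-u\|_Y^2\frac{dh}{|h|^{d+2s}}.\tag{6}$$
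Set $\|u\|_{Y_N}=\|u\|_Y+\|\Lambda u\|_Y\sim\|\langle\nabla/N\rangle^su\|_Y$.

Let $Q$ have side $L\ge N$. Splitting $J$ into $O((L/N)^\delta)$ intervals and using Theorem 3(a) gives the first estimate below. Dyadic summation gives the second.
$$\|u_Q\|_p\lesssim(L/N)^{\delta/2}\|u_Q\|_Y,\qquad\|u\|_p\lesssim\|\langle\nabla/N\rangle^\delta u\|_Y.\tag{7}$$

The next lemma decomposes into cubes whose side is the frequency of the potential. Kwak and Kwon [KK] use this device for non-algebraic nonlinearities.

**Lemma 5.1.** Put $Z(g)=(\|g\|_p\|g\|_{Y_N})^{2/d}$. Then
$$\iint|g|^{4/d}|w||z|\lesssim Z(g)\|w\|_Y\|z\|_Y.$$

*Proof.* By Cauchy–Schwarz and Fatou's lemma, we may assume that $w=z$ has finitely many modes. Let $V=|g|^{4/d}$, so that $\|V\|_{r'}=\|g\|_p^{4/d}$. By (7), $\|g^h-g\|_p\lesssim(N|h|)^{s/2}\|g\|_{Y_N}$. Hence
$$\|V^h-V\|_{r'}\lesssim\|g^h-g\|_p^\alpha\|g\|_p^{4/d-\alpha}\lesssim(N|h|)^{5\delta}\|g\|_{Y_N}^{4/d}.$$
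Put $V_N=P_{\le N}V$, and $V_L=P_LV$ for $L>N$. The geometric mean of the two bounds gives $\|V_L\|_{r'}\lesssim(N/L)^{5\delta/2}Z(g)$.

Decompose $w$ into cubes of side $L$. Only cubes at distance $O(L)$ interact in $\iint V_L|w|^2$. By (7), this integral is $O((L/N)^\delta\|V_L\|_{r'}\|w\|_Y^2)$. Sum over $L$. ∎

Since $|F(u)-F(v)|\lesssim(|u|^{4/d}+|v|^{4/d})|u-v|$, it follows that
$$\|\mathcal K(F(u)-F(v))\|_Y\lesssim(Z(u)+Z(v))\|u-v\|_Y.\tag{8}$$
Take $v=0$, and then take $v=u^h$ and use (6). This gives
$$\|\mathcal KF(u)\|_Y\lesssim Z(u)\|u\|_Y,\qquad\|\Lambda\mathcal KF(u)\|_Y\lesssim Z(u)\|\Lambda u\|_Y.\tag{9}$$

**Local well-posedness.** Take $N=1$. Bernstein's inequality at low frequencies and (7) at high frequencies give $Z(u)\lesssim|J|^c\|u\|_{Y^s}^{4/d}$ for some $c>0$. By (8) and (9), the Duhamel map is a contraction on a ball of $Y^s(J)$ with the complete metric of $Y$, where $|J|$ depends only on $\|u_0\|_{H^s}$. The solution lies in $C(J;H^s)$, is unique in $Y^s$, and continues as long as its $H^s$ norm stays bounded.

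By (8), the solution map is locally Lipschitz from the $L^2$ norm to $Y$, and $\|u^h-u\|_Y\lesssim\|u_0^h-u_0\|_2$. So the contribution of small $h$ to (6) is uniformly small along any sequence of data converging in $H^s$. This gives continuous dependence in $Y^s$.

Mass is conserved. To see this, differentiate $\|P_{\le L}u\|_2^2$ and let $L\to\infty$, using $u\in L^p$ and $F(u)\in L^{p'}$.

**Lemma 5.2.** Given $M$ and $B$, there are $C$ and $a_0>0$, independent of $N$, with the following property. Let $u$ solve (1) on $J=[t_0,t_1]$, where $|J|\le N^{-\delta}$. Suppose its mass is at most $M$, $\|u\|_p\le B$, and $\|\Lambda u(t_0)\|_2\le a\le a_0$. Then $\|u\|_Y\le C$ and $\|\Lambda u\|_Y\le Ca$.

*Proof.* Split $J$ into $O(1+(B/\kappa)^p)$ intervals on which $\|u\|_p\le\kappa$. Suppose $\|\Lambda u\|_2\le1$ at the left endpoint of one of them. By (9), the norm $X=\|u\|_{Y_N}$ on any initial segment of that interval satisfies
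$$X\lesssim1+M^{1/2}+\kappa^{2/d}X^{1+2/d}.$$
The norm $X$ is continuous in the right endpoint, because each Fourier mode is absolutely continuous. For small $\kappa=\kappa(M)$, a continuity argument gives $X\lesssim1+M^{1/2}$ and $Z(u)\ll1$. Then (9) bounds $\|\Lambda u\|_Y$ by a constant times $\|\Lambda u\|_2$ at the left endpoint. If $a_0$ is small, this can be iterated over all the intervals. ∎

## 6. Large solutions on intervals of length $N^{-\delta}$

**Proposition 6.1.** For $M<M_*$ there are $B$, $N_0$ and $a_1>0$ such that the following holds for $N\ge N_0$. If $u$ solves (1) on $J=[t_0,t_1]$ with $|J|\le N^{-\delta}$, mass at most $M$, and $\|\Lambda_Nu(t_0)\|_2\le a_1$, then $\|u\|_{L^p(J)}\le B$.

Fix a small $\omega=\omega(d,\Gamma,s)>0$ and a large integer $\ell=\ell(M)$, both specified below. Put $B=\ell^{1/p}\omega$. Suppose the proposition fails for this $B$. After shortening intervals, we obtain $N_n\to\infty$ and solutions $u_n$ on $[0,T_n]$, with $T_n\le N_n^{-\delta}$ and mass at most $M$, such that
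$$\|u_n\|_{L^p([0,T_n])}=B,\qquad\|u_n\|_Y\lesssim_{M,B}1,\qquad\|\Lambda_{N_n}u_n\|_Y\to0.\tag{10}$$
The last two properties come from Lemma 5.2. We pass to subsequences freely. Frames and extinction are used as in [IP, HK2], but we finish by counting and need no stability theory.

A **frame** is a sequence $\mathcal O=(K_n,\xi_n,t_n,x_n)$ with $K_n\to\infty$, $K_n=O(N_n)$, $\xi_n\in\Gamma^*$, $t_n\in[0,T_n]$ and $x_n\in\mathbb R^d$. It defines a symmetry of (1), acting on periodic lifts:
$$G_nw(t,x)=K_n^{-d/2}e^{-i(\xi_n\cdot x/K_n+|\xi_n|^2t/K_n^2)}\,w\Big(t_n+\frac t{K_n^2},\ x_n+\frac x{K_n}+\frac{2t\xi_n}{K_n^2}\Big).$$
Let $\mathcal S_0=\{\psi:\hat\psi\in C_c^\infty(\mathbb R^d)\}$. For $\psi\in\mathcal S_0$, define $g_n\psi\in L^2(\mathbb T)$ by
$$\langle f,g_n\psi\rangle=\int_{\mathbb R^d}(G_ne^{it\Delta}f)(0,x)\overline{\psi(x)}\,dx=K_n^{-d/2}\sum_\xi\hat f(\xi)e^{i(x_n\cdot\xi-t_n|\xi|^2)}\,\overline{\hat\psi\Big(\frac{\xi-\xi_n}{K_n}\Big)}.\tag{11}$$
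Riemann sums show that $\|g_n\psi\|_2\to\|\psi\|_2$. For two frames, put
$$d_n(\mathcal O,\mathcal O')=\frac{K_n}{K_n'}+\frac{K_n'}{K_n}+\frac{|\xi_n-\xi_n'|}{K_n}+K_n^2|t_n-t_n'|+K_n\operatorname{dist}(z_n,\Gamma),$$
where $z_n=x_n'-x_n-2(t_n'-t_n)\xi_n$.

**Lemma 6.2.**

(a) If $d_n(\mathcal O,\mathcal O')\to\infty$, then $\langle g_n\psi,g_n'\psi'\rangle\to0$ for all $\psi,\psi'\in\mathcal S_0$.

(b) Given $\kappa,M'>0$, there are $c>0$ and $\psi_0\in\mathcal S_0$ with the following property. Suppose $f_n$ has frequencies in a cube of side $O(N_n)$, $\|f_n\|_2^2\le M'$, and $\|e^{it\Delta}f_n\|_{L^p(J_n)}\ge\kappa$ for intervals $J_n\subset[0,T_n]$. Then some frame satisfies
$$t_n\in J_n,\qquad K_n^2|J_n|\ge1,\qquad\liminf|\langle f_n,g_n\psi_0\rangle|\ge c.$$

(c) For every frame and every $\psi\in\mathcal S_0$,
$$\lim_{R\to\infty}\limsup_n\|e^{it\Delta}g_n\psi\|_{L^p([0,\,t_n-RK_n^{-2}])}=0.$$

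*Proof.* (a) Along subsequences, consider the first term of $d_n$ that diverges.

* If the ratio of scales diverges, the inner product is $O((K_nK_n')^{-d/2}\min(K_n,K_n')^d)$.
* If the third term diverges, the Fourier supports are eventually disjoint.
* If the fourth diverges, use Lemma 2.2 and $T_n\to0$.
* If only the last diverges, Poisson summation gives the bound $C\sum_{y\in\Gamma}(1+K_n|z_n-y|)^{-d-1}$, which tends to $0$.

(b) Apply Theorem 3(b) with $\delta/2$ in place of $\delta$. This gives a point $(t_n,x_n)$ and a cube of side $K_n\ge|J_n|^{-1/2}\to\infty$. Bernstein's inequality forces $K_n=O(N_n)$. Let $\xi_n\in\Gamma^*$ lie within $O(1)$ of the centre of the cube. In (11), choose $\hat\psi_0$ sufficiently close in $L^2$ to the indicator of $[-\frac12,\frac12]^d$.

(c) Suppose this fails. Applying (b) along a subsequence gives a frame $\mathcal O'$ with $K_n^2|t_n-t_n'|\to\infty$ and $\langle g_n\psi,g_n'\psi_0\rangle\not\to0$. This contradicts (a). ∎

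**Lemma 6.3.** Let $\mathcal O$ be a frame with $K_n^2T_n\ge1$. Along a subsequence, the intervals $K_n^2([0,T_n]-t_n)$ converge to an interval with interior $I$, and $G_nu_n\to U$ in $L^2_{\rm loc}(I\times\mathbb R^d)$. The limit $U$ is a solution as in (D), with mass at most $M$.

Moreover, let $\tau_n\in[0,t_n]$. Along a further subsequence, $K_n^2(\tau_n-t_n)\to\tau\in[-\infty,0]$, and there is $\phi\in L^2(\mathbb R^d)$ such that
$$\langle e^{-i\tau_n\Delta}u_n(\tau_n),g_n\psi\rangle\to\langle\phi,\psi\rangle\qquad(\psi\in\mathcal S_0),\tag{12}$$
$$U(t)=e^{it\Delta}\phi-i\int_\tau^te^{i(t-t')\Delta}F(U(t'))\,dt',\qquad\|U(t)\|_2=\|\phi\|_2.\tag{13}$$

*Proof.* The functions $U_n=G_nu_n$ solve (1) on $\mathbb R^d/K_n\Gamma$ and are bounded there in $L^\infty_tL^2_x\cap L^p$. For fixed $L$, the equation shows that the functions $P_{\le L}U_n$ are uniformly bounded and equicontinuous. For compactness it remains to control the high frequencies on a box $\mathcal B=[-R,R]\times B(0,R)$.

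For free solutions we claim that, for large $L$ and $n$,
$$\|P_{>L}G_ne^{it\Delta}f\|^2_{L^2(\mathcal B)}\lesssim_R(K_n^{-1}+L^{-1})\|f\|_2^2.\tag{14}$$
Let $Q$ be the cube of side $c_RK_n$ centred at $\xi_n$, with $c_R$ small. The free solution
$$\sum_{\xi\in Q\cap\Gamma^*}e^{i((x-x_n)\cdot\xi-(t-t_n)|\xi|^2)}$$
has mass $\sim_RK_n^d$. Its modulus is $\gtrsim_RK_n^d$ on the region corresponding to $\mathcal B$. Apply Lemma 2.1 with this solution as $u_1$, with separation $\sim LK_n$ and time length $2RK_n^{-2}$. Rescaling gives (14).

By (10), the $2$-variation of $e^{-it\Delta}u_n(t)$ is bounded. So for any $\kappa\in(0,1)$, the interval $[0,T_n]$ splits into $O(\kappa^{-2})$ intervals, on each of which $u_n$ is within $\kappa$ of a free solution in $L^\infty_tL^2_x$. On the part of $\mathcal B$ where $U_n$ is defined, we get
$$\limsup_n\|P_{>L}U_n\|_{L^2}^2\lesssim_R\kappa^2+\kappa^{-2}L^{-1}.$$
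Thus a subsequence converges in $L^2_{\rm loc}$ and almost everywhere. By Fatou's lemma, the limit $U$ lies in $L^\infty_tL^2_x\cap L^p$ and has mass at most $M$. Also $F(U_n)\rightharpoonup F(U)$ in $L^{p'}_{\rm loc}$.

A diagonal argument gives (12). With $z=e^{it\Delta}\psi$, Duhamel's formula reads
$$\int_{\mathbb R^d}U_n(t)\overline{z(t)}\,dx=\langle e^{-i\tau_n\Delta}u_n(\tau_n),g_n\psi\rangle-i\int_{K_n^2(\tau_n-t_n)}^t\int_{\mathbb R^d}F(U_n)\bar z\,dx\,dt'.$$
On bounded time ranges we may pass to the limit, since $z$ decays rapidly in $x$. The contribution of $t'<-R$ is at most
$$B^{p-1}\|e^{it\Delta}g_n\psi\|_{L^p([0,\,t_n-RK_n^{-2}])},$$
which is controlled by Lemma 6.2(c). This proves the integral equation in (13). The Euclidean Strichartz inequality then gives $U\in C(I;L^2)$. Conservation of mass, with $t\to\tau$, gives $\|U(t)\|_2=\|\phi\|_2$. ∎

*Proof of Proposition 6.1.* Partition $[0,T_n]$ into intervals $J_n^k$, $1\le k\le\ell$, with $\|u_n\|_{L^p(J_n^k)}=\omega$. Let $\tau_n^k$ be the left endpoint of $J_n^k$, and put $f_n^k=e^{-i\tau_n^k\Delta}u_n(\tau_n^k)$.

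By (7) and (10), $P_{>N_n}u_n\to0$ in $L^p$ and $P_{>N_n}f_n^k\to0$ in $L^2$. Theorem 3(a), its dual, and the Christ–Kiselev lemma [CK] give
$$\|P_{\le N_n}(u_n-e^{it\Delta}f_n^k)\|_{L^p(J_n^k)}\le C\omega^{p-1}.$$
Choose $\omega$ so that the right side is at most $\omega/4$. Then $\|e^{it\Delta}P_{\le N_n}f_n^k\|_{L^p(J_n^k)}\ge\omega/2$ for large $n$.

Lemma 6.2(b) provides frames $\mathcal O^k$. Lemma 6.3, with $\tau_n=\tau_n^k$, provides $U^k$ and $\phi^k$ with $|\langle\phi^k,\psi_0\rangle|\ge c$. Here $c$ and $\psi_0$ do not depend on $\ell$.

Let $J^k$ be the limit of the intervals $J_n^k$, rescaled in the frame $\mathcal O^k$. It contains a unit interval $J'\subset[-1,1]$. By Hölder's inequality, (13) and the Euclidean Strichartz inequality,
$$c\le\Big|\int_{J'}\langle e^{it\Delta}\phi^k,e^{it\Delta}\psi_0\rangle\,dt\Big|\lesssim_{\psi_0}\|U^k\|_{L^p(J^k\times\mathbb R^d)}+\|U^k\|^{p-1}_{L^p(J^k\times\mathbb R^d)}.$$
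So there is $c_3>0$, independent of $\ell$, such that
$$\|U^k(t)\|_2\ge c_3,\qquad\|U^k\|_{L^p(J^k\times\mathbb R^d)}\ge c_3.\tag{15}$$

We may assume that each sequence $d_n(\mathcal O^k,\mathcal O^l)$ is bounded or tends to infinity. Select an index $k$, discard every $l$ for which $d_n(\mathcal O^k,\mathcal O^l)$ is bounded (including $l=k$), and repeat until no index remains.

*Each step discards at most $(S(M)/c_3)^p$ indices.* Suppose $d_n(\mathcal O^k,\mathcal O^l)$ is bounded. After changing $x_n^l$ by elements of $\Gamma$, the two rescalings differ by a Euclidean symmetry with bounded parameters. Passing to the limit gives
$$|U^l|(t,x)=\lambda^{d/2}|U^k|(t_*+\lambda^2t,\ x_*+\lambda x+vt)$$
for some $\lambda>0,t_*,x_*,v$. This transformation preserves the $L^p$ norm. By (15), $U^k$ has $L^p$ norm at least $c_3$ on the limit of the intervals $J_n^l$ rescaled in the frame $\mathcal O^k$. For different $l$ these limits have disjoint interiors, so (D) gives the claim.

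*There are at most $4M/c_3^2$ steps.* Apply Lemma 6.3 again, now with $\tau_n=0$. By (12), (13) and (15), there are unit vectors $\psi^k\in\mathcal S_0$ with
$$\lim_n|\langle u_n(0),g_n^k\psi^k\rangle|\ge c_3/2.$$
For the selected indices, the vectors $g_n^k\psi^k$ are asymptotically orthonormal by Lemma 6.2(a). Bessel's inequality gives the claim.

Therefore $\ell\le4Mc_3^{-2}(S(M)/c_3)^p$. Choosing $\ell$ larger than this number gives a contradiction. ∎

## 7. Almost conservation and proof of Theorem 1

Let $m$ be smooth and radial, with $0<m\le1$, $m(\xi)=1$ for $|\xi|\le1$, and $m(\xi)=|\xi|^{s-1}$ for $|\xi|\ge2$. Let $\mathcal I$ have symbol $m(\xi/N)$, so that $\|\nabla\mathcal Iu\|_2\sim N\|\Lambda u\|_2$. Put
$$E(v)=\int_{\mathbb T}\frac12|\nabla v|^2+\frac\mu p|v|^p,\qquad a=N^{-s/2}.$$

**Proposition 7.1.** Fix $M<M_*$ and $C_1$, and let $N$ be large. Suppose $u$ solves (1) on $J=[t_0,t_1]$ with $|J|\le N^{-\delta}$, mass at most $M$, and $\|\Lambda u(t_0)\|_2\le C_1a$. Then
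$$|E(\mathcal Iu(t_1))-E(\mathcal Iu(t_0))|\lesssim_{M,C_1}a^{\alpha/2}(aN)^2.$$

*Proof.* Proposition 6.1 and Lemma 5.2 give $\|u\|_Y\lesssim1$ and $\|\Lambda u\|_Y\lesssim a$.

Let $\mathcal I_R=\mathcal IP_{\le R}$ with $R\gg N$, and put $v=\mathcal I_Ru$. Since $E$ is continuous on $H^1$, it suffices to bound the increment of $E(v)$ uniformly in $R$. With $G=\mathcal I_RF(u)-F(v)$, the equation gives
$$|E(v(t_1))-E(v(t_0))|\le\iint|\nabla v||\nabla G|+\Big|\iint\overline{F(v)}\,G\Big|.\tag{16}$$
Comparing symbols and using (7), we have
$$\|v\|_{Y_N}\lesssim1,\qquad\|\nabla v\|_Y\lesssim aN,\qquad\|u-v\|_p\lesssim a,$$
$$\|u^h-u\|_Y\lesssim a\max\big((N|h|)^s,N|h|\big),\qquad\|u^h-u\|_p\lesssim a\max\big((N|h|)^{s-\delta},N|h|\big).\tag{17}$$

*The first term of (16).* Let $k$ be the Euclidean kernel of $\nabla\mathcal I_R$. It is a real Schwartz function with mean zero. Its symbol, rescaled by $N$, has order $s$ uniformly in $R$. Hence
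$$|k(h)|\lesssim N^{d+1}(N|h|)^{-d-s}\langle Nh\rangle^{-10}.$$
Writing $F'$ for the real differential of $F$, we have the identity
$$\nabla G=\int k(h)\big[F(u^h)-F(u)-F'(u)(u^h-u)\big]\,dh+(F'(u)-F'(v))\nabla v.$$
Also $|F'(z)-F'(z')|\lesssim|z-z'|^\alpha(|z|+|z'|)^{4/d-\alpha}$. If $\|g_1\|_{Y_N},\|g_2\|_{Y_N}\lesssim1$, then Hölder's inequality and Lemma 5.1 give
$$\iint|g_1|^\alpha|g_2|^{4/d-\alpha}|w||z|\lesssim\|g_1\|_p^{\alpha/2}\|w\|_Y\|z\|_Y.$$
Use this with $z=\nabla v$. For the integral in the identity take $g_1=w=u^h-u$. For the last term take $g_1=u-v$ and $w=\nabla v$. By (17),
$$\iint|\nabla v||\nabla G|\lesssim a^{\alpha/2}(aN)^2\Big(1+\int_{\mathbb R^d}\frac{\max(|h|^{s+(s-\delta)\alpha/2},|h|^{1+\alpha/2})}{|h|^{d+s}\langle h\rangle^{10}}\,dh\Big).$$
The integral on the right is finite.

*The second term of (16).* For dyadic $L\ge1$, with $P_1=P_{\le1}$, put
$$e_L=\min(1,aN/L)\max(1,L/N)^\delta,\qquad\nu=4/(d+2).$$
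By (7), $\|v^h-v\|_p\lesssim\langle Lh\rangle e_L$. The Gagliardo–Nirenberg inequality gives $\|v(t)\|_p^p\lesssim(aN)^2$, that is, $\|v\|^{4/d}_{L^\infty_tL^p_x}\lesssim(aN)^\nu$.

For $L>1$ the kernel of $P_L$ has mean zero, so we may estimate $P_LF(v)$ through $F(v^h)-F(v)$. For $L=1$ we estimate it directly. Hölder's inequality gives
$$\|P_LF(v)\|_{p'}\lesssim e_L,\qquad\|P_LF(v)\|_{L^p_tL^{p'}_x}\lesssim(aN)^\nu e_L.$$
Since $d(1/p'-1/p)=2-\nu$, Bernstein's inequality yields
$$\|P_LF(v)\|_p\lesssim L^2(aN/L)^\nu e_L.\tag{18}$$

In the same way, (17) gives $\|P_LF(u)\|_{p'}\lesssim a(N/L)^{s-\delta}$ for $L\gtrsim N$. At these frequencies $\mathcal I_R$ has $L^{p'}$ operator norm $O((N/L)^{1-s})$. Hence $\|P_LG\|_{p'}\lesssim e_L$ for $L\gtrsim N$. Writing $G=(\mathcal I_R-1)F(u)+F(u)-F(v)$ also gives $\|G\|_{p'}\lesssim a$.

Combining these bounds with (18),
$$\Big|\iint\overline{F(v)}\,G\Big|\lesssim\sum_{L\le N}L^2\Big(\frac{aN}L\Big)^\nu e_L\,a+\sum_{L>N}L^2\Big(\frac{aN}L\Big)^\nu e_L^2.$$
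Each term of the first sum is at most $(aN)^2a^{\min(1,\nu)}$. The terms of the second equal $(aN)^2a^\nu(N/L)^{\nu-2\delta}$, and $2\delta<\nu$. So the total is $O((aN)^2a^{\min(1,\nu)}\log N)$. This suffices, because $\min(1,\nu)>\alpha/2$. ∎

*Proof of Theorem 1.* Let $M=\|u_0\|_2^2<M_*$. We first check that
$$E(v)\ge c_M\|\nabla v\|_2^2-C_M\qquad\text{whenever }\|v\|_2^2\le M.\tag{19}$$
This is clear if $\mu=1$. If $\mu=-1$, use Weinstein's inequality [W] on $\mathbb R^d$:
$$\|w\|_p^p\le\tfrac p2M_*^{-2/d}\|\nabla w\|_2^2\|w\|_2^{4/d}.$$
Choose real smooth functions $\chi_j$ on $\mathbb T$ with small supports and $\sum\chi_j^2=1$. Then
$$\|v\|_p^2\le\sum\|\chi_jv\|_p^2,\qquad\sum\|\nabla(\chi_jv)\|_2^2\le\|\nabla v\|_2^2+CM.$$
Apply Weinstein's inequality to each $\chi_jv$, and then Hölder's inequality in $j$. This gives
$$\|v\|_p^p\le\tfrac p2(M/M_*)^{2/d}\big(\|\nabla v\|_2^2+CM\big),$$
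which proves (19).

Since $\|\mathcal Iu(t)\|_2^2\le M$, (19) provides $C_1=C_1(M)$ such that
$$E(\mathcal Iu(t))\le(aN)^2\quad\Longrightarrow\quad\|\Lambda u(t)\|_2\le C_1a.$$
Initially, $E(\mathcal Iu_0)\lesssim_MN^{2-2s}\|u_0\|_{H^s}^2$. For large $N$ this is at most $\frac12(aN)^2=\frac12N^{2-s}$.

We may therefore iterate Proposition 7.1 for $ca^{-\alpha/2}=cN^{5\delta/2}$ steps of length $N^{-\delta}$, as long as the solution exists, while keeping $E(\mathcal Iu)\le(aN)^2$. For all large dyadic $N$ and all $t\in[0,N^\delta]$ in the maximal interval of existence, this gives
$$\|u(t)\|_{H^s}\lesssim\|\mathcal Iu(t)\|_{H^1}\lesssim N.$$
By the local theory, the solution exists for all positive times. Taking $N\sim C(u_0)(1+t)^{1/\delta}$ gives the stated growth bound. Negative times follow by time reversal. Uniqueness and continuous dependence were proved in Section 5. ∎
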